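\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\ee}{\mathfrak e}
\renewcommand{\Re}{\operatorname{Re}}

\title{\sc Painlev\'e representations for every even $\beta$: the Tracy--Widom
law and joint moments of characteristic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every even $\beta$, the Tracy--Widom distribution $F_\beta$
is a component of the solution of an explicit tridiagonal linear system of size
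$\beta/2$. The coefficients are rational in the independent variable, the
Hastings--McLeod solution of Painlev\'e~II and its derivative. Such formulas
were previously available for $\beta=2,4,6$. We prove a parallel result for the
Laplace transform of the first inverse power sum of the hard-edge point process.
There the coefficients are the $\sigma$-Painlev\'e~III$'$ functions by which
Assiotis, Bothner, Keating, Simm and Wei describe joint moments over the
orthogonal and symplectic groups. This yields Painlev\'e representations for
joint moments of Laguerre $\beta$-ensemble characteristic polynomials with
non-integer exponents. As an application, we establish for even $\beta$ the
left-tail asymptotics of $F_\beta$ predicted by Borot, Eynard, Majumdar and
Nadal, apart from the value of the constant factor.
\end{abstract}

\tableofcontents

\section{Introduction}

Many limit laws of random matrix theory can be written in terms of Painlev\'e
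transcendents. The best known are the largest-eigenvalue laws of Tracy and Widom
\cite{TW1,TW2}. Further examples come from joint moments of characteristic
polynomials and their derivatives, which model mean values of $L$-functions; see
\cite{ABGS,AGKW,ABKSW,BW}. These results rest on determinantal or Pfaffian
formulas, which are available for $\beta=1,2,4$. The limit laws themselves exist
for every $\beta>0$, and it is a long-standing question whether they remain
integrable beyond the three classical values.

In this paper we answer this question for two such laws and all even $\beta$.
Throughout we write
\[
\kappa=\beta/2 .
\]
The first law lives at the hard edge.

\begin{defn}\label{def:hard}
For $\alpha>-1$, let $\lambda_1<\dots<\lambda_n$ have density proportional to
\begin{equation}\label{laguerre}
\prod_{i<j}|\lambda_i-\lambda_j|^{\beta}\prod_{k=1}^n\lambda_k^{\alpha}\e^{-\lambda_k}
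\end{equation}
on $(0,\infty)^n$. We denote by $\Lambda_1<\Lambda_2<\cdots$ the limit in law of
the points $\kappa n\lambda_k$, and we put $\ee_\beta(\alpha)=\sum_k1/\Lambda_k$.
\end{defn}

The limit was constructed by Ram\'irez and Rider \cite[Theorem 1]{RR}. Their
proof shows that the inverse of the bidiagonal matrix model converges in
Hilbert--Schmidt norm to an explicit integral operator. Hence
\begin{equation}\label{l1}
\big((\kappa n\lambda_k)^{-1}\big)_{k\ge1}\longrightarrow
\big(\Lambda_k^{-1}\big)_{k\ge 1}\quad\text{in law in }\ell^1 ,
\end{equation}
and $\ee_\beta(\alpha)<\infty$ is the squared norm of that operator. In our
normalisation this reads
\begin{equation}\label{functional}
\ee_\beta(\alpha)\overset{\mathrm d}{=}\int_0^\infty\e^{-\kappa y}M_y\,\dd y,\qquad
M_y=\int_y^\infty\e^{-(\alpha+1)(x-y)-\sqrt2(B_x-B_y)}\,\dd x,
\end{equation}
where $B$ is a standard Brownian motion.

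For $\beta=2$ and $\alpha=a$, the $\Lambda_k$ form the Bessel point process. It
is scaled so that $\ee_2(a)$ is the limit of $N^{-2}\sum_j1/x_j$ for the Jacobi
unitary ensemble on $(0,1)$. Set
\begin{equation}\label{defH}
H_a(t)=t\frac{\dd}{\dd t}\log\E\big[\e^{-t\ee_2(a)}\big],\qquad a>-1,\ t>0 .
\end{equation}
The following result of Assiotis, Bothner, Keating, Simm and Wei is our starting
point. The differential equation also appears in \cite{ABGS}.

\begin{prop}[\cite{ABKSW}]\label{prop:source}
The function $H=H_a$ satisfies the $\sigma$-Painlev\'e \textnormal{III}$'$
equation
\[
(tH'')^2=(1+aH')^2-4(H')^2(tH'-H).
\]
The transcendent $\sigma(x;a)=H_a(x/2)-x$ gives an integral representation of
$\E[(1+\ee_2(a)/2)^h]$ for $\Re h<a+1$. For $a=s+\frac12$ and $a=s-\frac12$,
these moments are, up to explicit factors, the leading coefficients of the joint
moments of the characteristic polynomial and its second derivative over
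$\mathrm{USp}(2N)$ and $\mathrm{SO}(2N)$, respectively.
\end{prop}

For general $\beta$, limits of joint moments and formulas at integer values of a
parameter were obtained in \cite{Fo,AGS}. We know of no Painlev\'e
representation of them for $\beta>4$.

The second law is the Tracy--Widom distribution $F_\beta$. We normalise it as in
\cite{RRV}, so that it is the distribution function of minus the lowest
eigenvalue of $-\partial_x^2+x+\frac2{\sqrt\beta}B'_x$ on $(0,\infty)$ with a
Dirichlet condition. The boundary condition $f'(0)=wf(0)$ gives the spiked laws
$F_{\beta,w}$ of Bloemendal and Vir\'ag.

\begin{prop}[{\cite[Theorem 1.7]{BV}}]\label{prop:BV}
Let $X$ solve
\[
\dd X_x=\tfrac2{\sqrt\beta}\,\dd B_x+(x-X_x^2)\,\dd x,\qquad X_{x_0}=w .
\]
Almost surely, $X$ either explodes to $-\infty$ in finite time or tends to
$+\infty$. The second alternative has probability $F_{\beta,w}(x_0)$. Moreover,
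$F_{\beta,w}(x)$ increases to $F_\beta(x)$ as $w\to+\infty$.
\end{prop}

Bloemendal and Vir\'ag rederived the Painlev\'e~II formulas for $\beta=2,4$ from
this diffusion. Rumanov \cite{Ru1} found, for each even $\beta$, a Lax pair for
its backward equation. The coefficients of that Lax pair are governed by a
nonlinear system of $\beta/2$ particles of Calogero--Painlev\'e type, which he
reduced to Painlev\'e~II for $\beta=6$ in \cite{Ru2}. Grava, Its, Kapaev and
Mezzadri \cite{GIKM} justified the resulting formula for $F_6$ under an
assumption on the global solvability of an auxiliary equation. The case
$\beta=6$ was studied further in \cite{Li,IP}. To our knowledge, no
representation of $F_\beta$ by a Painlev\'e~II transcendent has been obtained
for any $\beta>6$.

\subsection{Main results}

Let $u$ be the Hastings--McLeod solution \cite{HM},
\[
u''=2u^3+tu,\qquad u(t)\sim\mathrm{Ai}(t)\quad(t\to+\infty).
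\]
It is smooth and positive on $\R$. Put
\[
v(t)=\int_t^\infty u(s)^2\,\dd s=(u')^2-tu^2-u^4 .
\]
Starting from $p_1=u^2$, $q_1=-u'/u$ and $v_0=v$, define for $j\ge1$
\begin{equation}\label{chain}
p_{j+1}=q_j^2-t-p_j,\qquad q_{j+1}=\frac{j}{p_{j+1}}-q_j,\qquad v_j=v_{j-1}-q_j .
\end{equation}
These functions are rational in $t,u,u'$. By Lemma \ref{lem:chain} they have no
real singularities.

\begin{thm}\label{thm:soft}
Let $\beta=2\kappa$ with $\kappa\in\mathbb N$. The linear system
\begin{equation}\label{softsystem}
\kappa\,y_j'=(v_j-jq_j)\,y_j-(\kappa-j)\,p_j\,y_{j-1}-(j+1)\,y_{j+1},
\qquad 0\le j\le\kappa-1,
\end{equation}
with $y_{-1}=y_\kappa=0$, has a unique solution on $\R$ such that
\begin{equation}\label{softbc}
y_0(t)\to1,\qquad y_j(t)=O\big(u(t)^2\big)\quad(j\ge1),\qquad t\to+\infty .
\end{equation}
For all $x\in\R$,
\[
F_\beta(x)=y_0(\kappa^{2/3}x).
\]
More generally, with the functions $\varphi_j$ of \eqref{defphi},
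\begin{equation}\label{spiked}
F_{\beta,w}(x)=\sum_{j=0}^{\kappa-1}y_j(\kappa^{2/3}x)\,
\varphi_j(\kappa^{2/3}x,\kappa^{1/3}w),\qquad w\in\R .
\end{equation}
\end{thm}

The $j$-th equation can be solved for $y_{j+1}$. Thus $F_\beta(\kappa^{-2/3}t)$
satisfies a linear differential equation of order $\beta/2$ whose coefficients
are rational in $t,u,u'$.

\begin{rmk}
For $\kappa=1$ we get $y_0=\exp(-\int_t^\infty v)=F_2$. For $\kappa=2$ the
solution is
\[
y_0=F_2^{1/2}\cosh\Big(\frac12\int_t^\infty u\Big),\qquad
y_1=uF_2^{1/2}\sinh\Big(\frac12\int_t^\infty u\Big),
\]
which is the formula of \cite{TW2}. For $\kappa=3$ the system is
\begin{gather*}
3y_0'=vy_0-y_1,\qquad 3y_1'=\Big(v+\frac{2u'}u\Big)y_1-2u^2y_0-2y_2,\\
3y_2'=\Big(v-\frac{2u'}u-\frac{3u^2}v\Big)y_2-\frac v{u^2}\,y_1 .
\end{gather*}
\end{rmk}

The leading term of $\log F_\beta(x)$ as $x\to-\infty$ was found in \cite{RRV}.
The asymptotics of $F_\beta$ itself were proved for $\beta=1,2,4$ in \cite{BBD}
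and predicted for all $\beta$ in \cite{BEMN}. Theorem \ref{thm:soft} confirms the
prediction for even $\beta$, except that we do not evaluate the constant.

\begin{cor}\label{cor:tail}
For each even $\beta$ there is a constant $\tau_\beta>0$ such that, as
$x\to-\infty$,
\[
F_\beta(x)\sim\tau_\beta\,|x|^{\frac18\left(\frac\beta2+\frac2\beta-3\right)}
\exp\left(-\frac{\beta|x|^3}{24}
+\frac{\sqrt2}3\Big(\frac\beta2-1\Big)|x|^{3/2}\right).
\]
\end{cor}

At the hard edge, the coefficients are linear in the functions $H_a$ of
Proposition \ref{prop:source}.

\begin{thm}\label{thm:hard}
Let $\beta=2\kappa$ with $\kappa\in\mathbb N$, and let $\alpha>\kappa-2$. For
$0\le j\le\kappa-1$ put
\[
U_j=(\kappa-1-j)\big(H_{\alpha-j+1}-H_{\alpha-j}\big),\qquad
V_j=j\big(\alpha-j+1+H_{\alpha-j+2}-H_{\alpha-j}\big).
\]
The linear system
\begin{equation}\label{hardsystem}
\kappa t\,Y_j'=\big(H_{\alpha-j}-U_j-V_j\big)Y_j+U_{j-1}Y_{j-1}+V_{j+1}Y_{j+1},
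\qquad 0\le j\le\kappa-1,
\end{equation}
with $Y_{-1}=Y_\kappa=0$, has a unique solution on $(0,\infty)$ that tends to
$(1,0,\dots,0)$ as $t\downarrow0$. For all $t>0$,
\[
\E\big[\e^{-t\ee_\beta(\alpha)}\big]=\sum_{j=0}^{\kappa-1}Y_j(t).
\]
\end{thm}

For $\beta=2$, the condition $\alpha>\kappa-2$ is the whole admissible range.
For larger $\beta$ it includes every $\alpha\ge\kappa-1$, and so all the
analogues of square and rectangular Wishart matrices. We do not treat
$-1<\alpha\le\kappa-2$.

\begin{cor}\label{cor:moments}
Let $\beta=2\kappa\ge4$ be even, and let $P_n(x)=\prod_k(\lambda_k-x)$, where
the $\lambda_k$ have the law \eqref{laguerre} with exponent $\alpha_0>-1$.
Suppose that $\alpha=\alpha_0+s>\kappa-2$ and $0\le\Re h<\alpha+1$. Then
\[
\lim_{n\to\infty}
\frac{\E\big[P_n(0)^{s-h}|P_n'(0)|^h\big]}{(\kappa n)^h\,\E\big[P_n(0)^s\big]}
=\E\big[\ee_\beta(\alpha)^h\big].
\]
For every $c\ge0$ and every integer $m>\Re h$,
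\[
\E\big[(c+\ee_\beta(\alpha))^h\big]=\frac{(-1)^m}{\Gamma(m-h)}
\int_0^\infty t^{m-h-1}\frac{\dd^m}{\dd t^m}
\Big(\e^{-ct}\sum_{j=0}^{\kappa-1}Y_j(t)\Big)\,\dd t .
\]
\end{cor}

The case $c=2$ is the analogue for even $\beta$ of the representation in
Proposition \ref{prop:source}.

\subsection{Proof strategies}

Both laws are boundary values of solutions of a backward Kolmogorov equation.
After rescaling, $\beta$ enters each equation only through the coefficient of
the time derivative. The two operators are
\begin{equation}\label{operators}
\mathcal L_\kappa=\kappa\partial_t+\partial_z^2+(t-z^2)\partial_z,\qquad
\mathcal M_{\kappa,\alpha}=\kappa t\partial_t-D^2+(\alpha+1)D-t\partial_z+z,
\end{equation}
where $D=z\partial_z$. At the soft edge we construct functions
$\varphi_0,\varphi_1,\dots$ from the $\beta=2$ theory on which
$\mathcal L_\kappa$ acts, up to a multiplier depending only on $t$, as
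\[
(\kappa-1-j)\,\partial_t+j\,(\partial_t+z).
\]
The operator $\partial_t$ raises the index $j$ by one, while $\partial_t+z$
lowers it by at most one. If $\kappa$ is an integer, the raising term vanishes
at $j=\kappa-1$. The span of $\varphi_0,\dots,\varphi_{\kappa-1}$ over functions
of $t$ is then invariant, and the equation $\mathcal L_\kappa F=0$ reduces on it
to \eqref{softsystem}. The hard edge works in the same way, with $t\partial_t$
and $t\partial_t+D$ as the raising and lowering operators.

The reduced systems are linear, so their solutions exist globally. To identify a
solution with the desired law, we show that it is bounded with the right limits
and apply the martingale argument of \cite{BV}.

The idea of combining the $\beta=2$ wave functions with coefficients polynomial
in $z$ is due to \cite{BV} for $\beta=4$ and to \cite{Ru2,GIKM} for $\beta=6$.
The recursion \eqref{chain} is the classical B\"acklund chain of Painlev\'e~II
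\cite{Ok,FW}. The new points are the invariant subspace for every even $\beta$
and the selection of the correct solution in it.

\subsection{Contiguous functions at the soft edge}

Let $(f,g)$ be the Baik--Rains solution \cite{BR} of the Lax pair
\begin{equation}\label{lax}
\partial_z\binom fg=
\begin{pmatrix}u^2&-zu-u'\\-zu+u'&z^2-t-u^2\end{pmatrix}\binom fg,\qquad
\partial_t\binom fg=\begin{pmatrix}0&u\\u&-z\end{pmatrix}\binom fg,
\end{equation}
with $f(t,0)=g(t,0)=\exp(-\int_t^\infty u)$. It is known that
$F_{2,z}(t)=f(t,z)F_2(t)$; see \cite{Ba,BV}. By Proposition \ref{prop:BV},
\begin{equation}\label{fbounds}
0\le f\le1,\qquad f(t,z)\text{ increases to }1\text{ as }z\to+\infty .
\end{equation}
Define
\begin{equation}\label{defphi}
\varphi_0=f,\qquad\varphi_1=g/u,\qquad
p_{j+1}\varphi_{j+1}=\varphi_{j-1}+(q_j-z)\varphi_j\quad(j\ge1).
\end{equation}

\begin{prop}\label{prop:softcont}
For $j\ge0$,
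\begin{equation}\label{softcont1}
\partial_t\varphi_j=p_{j+1}\varphi_{j+1},\qquad
(\mathcal L_1-jz+v_j)\varphi_j=0 .
\end{equation}
For $j\ge1$,
\begin{equation}\label{softcont2}
(\partial_t+z)\varphi_j=\varphi_{j-1}+q_j\varphi_j,\qquad
\partial_z\varphi_j=(z^2-t-p_j)\varphi_j-(z+q_j)\varphi_{j-1}.
\end{equation}
\end{prop}

This is proved in Section \ref{sec:chain}. The bounds we need on $y_j$ and
$\varphi_j$ are in Section \ref{sec:estimates}.

\subsection{Contiguous functions at the hard edge}

For $a>-1$ and $t,z>0$, define
\[
\psi_a(t,z)=
\frac{\E\big[\e^{-t\ee_2(a)}\prod_k(1+z/\Lambda_k)^{-1}\big]}
{\E\big[\e^{-t\ee_2(a)}\big]},
\]
where the $\Lambda_k$ are those of Definition \ref{def:hard} with $\beta=2$ and
$\alpha=a$. This function is smooth and takes values in $[0,1]$. It tends to $1$
as $z\downarrow0$, and also as $(t,z)\to(0,0)$.

\begin{prop}\label{prop:hardcont}
We have
\begin{align}
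(\mathcal M_{1,a}+H_a)\psi_a&=0,&&a>-1,\label{hc0}\\
t\partial_t\psi_a&=(H_{a+1}-H_a)(\psi_a-\psi_{a-1}),&&a>0,\label{hc1}\\
(t\partial_t+D)\psi_a&=(a+1+H_{a+2}-H_a)(\psi_a-\psi_{a+1}),&&a>-1.\label{hc2}
\end{align}
\end{prop}

This is proved in Section \ref{sec:hard}. The main results are deduced in
Section \ref{sec:proofs}.

\section{The B\"acklund Chain of the Hastings--McLeod Solution}\label{sec:chain}

Put $q_0=-q_1$, so that $p_{j+1}(q_j+q_{j+1})=j$ for all $j\ge0$.

\begin{lem}\label{lem:chain}
For $j\ge1$, the functions $p_j$ and $q_j$ are smooth on $\R$, and $p_j>0$. They
satisfy
\begin{equation}\label{toda}
p_j'=p_j(q_{j-1}-q_j),\qquad q_j'=p_{j+1}-p_j,\qquad v_{j-1}'=-p_j .
\end{equation}
As $t\to+\infty$, we have $q_j\sim\sqrt t$ and $p_{j+1}\sim j/(2\sqrt t)$.
\end{lem}

\begin{proof}
We show by induction that $p_j>0$ and $q_j$ are smooth, that $p_j\to0$ and
$q_j\sim\sqrt t$ as $t\to+\infty$, and that
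\begin{equation}\label{ham}
p_j'=j-1-2p_jq_j,\qquad q_j'=q_j^2-t-2p_j .
\end{equation}
For $j=1$ this follows from the equation for $u$ and its Airy asymptotics.
Assume it for some $j$. Then $p_{j+1}=q_j^2-t-p_j$ is smooth and $o(t)$, and
\[
p_{j+1}'=2q_j(p_{j+1}-p_j)-1-(j-1)+2p_jq_j=2q_jp_{j+1}-j .
\]
The nonzero solutions of the homogeneous equation $p'=2q_jp$ grow faster than
any power of $t$. Therefore
\[
p_{j+1}(t)=j\int_t^\infty\exp\Big(-2\int_t^sq_j\Big)\,\dd s .
\]
This is positive on $\R$ and asymptotic to $j/(2\sqrt t)$. Hence
$q_{j+1}=j/p_{j+1}-q_j$ is smooth and asymptotic to $\sqrt t$. Substituting
$q_j=j/p_{j+1}-q_{j+1}$ gives $p_{j+1}'=j-2p_{j+1}q_{j+1}$. Finally,
\[
q_{j+1}'=\frac{j^2}{p_{j+1}^2}-\frac{2jq_j}{p_{j+1}}-q_j^2+t+2p_j
=q_{j+1}^2-2q_j^2+t+2p_j=q_{j+1}^2-t-2p_{j+1}.
\]
This completes the induction. The first two identities in \eqref{toda} are
\eqref{ham} rewritten with \eqref{chain}. The third follows from the second and
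$v'=-p_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:softcont}]
The identity $\partial_t\varphi_j=p_{j+1}\varphi_{j+1}$ for $j=0,1$ is the second
equation in \eqref{lax}. Suppose that it holds for $j-1$ and $j$. Differentiating
\eqref{defphi} and using \eqref{toda} gives
\[
\partial_t(p_{j+1}\varphi_{j+1})
=p_{j+1}\varphi_j+(q_j-z)p_{j+1}\varphi_{j+1}.
\]
Since $p_{j+1}'=p_{j+1}(q_j-q_{j+1})$, we get
$\partial_t\varphi_{j+1}=\varphi_j+(q_{j+1}-z)\varphi_{j+1}=p_{j+2}\varphi_{j+2}$.
This proves the first identities in \eqref{softcont1} and \eqref{softcont2}.

Next we claim that
\begin{equation}\label{zder}
\partial_z\varphi_j=p_{j+1}p_{j+2}\varphi_{j+2}-j\varphi_{j+1},\qquad j\ge0 .
\end{equation}
For $j=0$, the right side is $u^2f-(zu+u')g$, as required by \eqref{lax}. If
\eqref{zder} holds for $j$, differentiate it in $t$ and divide by $p_{j+1}$:
\[
\partial_z\varphi_{j+1}=p_{j+2}p_{j+3}\varphi_{j+3}
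+p_{j+2}\Big(q_j-q_{j+2}-\frac j{p_{j+1}}\Big)\varphi_{j+2}.
\]
The last coefficient is $-p_{j+2}(q_{j+1}+q_{j+2})=-(j+1)$, which proves the
claim. Eliminating $\varphi_{j+2}$ from \eqref{zder} by \eqref{defphi}, we find
\begin{equation}\label{zder2}
\partial_z\varphi_j=p_{j+1}\varphi_j-p_{j+1}(z+q_j)\varphi_{j+1}.
\end{equation}
For $j\ge1$, eliminating $\varphi_{j+1}$ as well gives the second identity in
\eqref{softcont2}.

It remains to show that $\mathcal H_j\varphi_j=0$, where
$\mathcal H_j=\mathcal L_1-jz+v_j$. The first matrix in \eqref{lax} has trace
$z^2-t$ and determinant $v$, and the first row of its $z$-derivative is $(0,-u)$.
The Cayley--Hamilton theorem therefore gives
\[
\partial_z^2f+(t-z^2)\partial_zf=-ug-vf .
\]
Since $\partial_tf=ug$, this says that $\mathcal H_0\varphi_0=0$. By \eqref{toda}
and \eqref{zder2},
\begin{align*}
\partial_t(\mathcal H_j\varphi_j)
&=\mathcal H_j(p_{j+1}\varphi_{j+1})+\partial_z\varphi_j-p_{j+1}\varphi_j\\
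&=p_{j+1}\big(\mathcal H_j+(q_j-q_{j+1})-(z+q_j)\big)\varphi_{j+1}
=p_{j+1}\mathcal H_{j+1}\varphi_{j+1}.
\end{align*}
The result follows by induction.
\end{proof}

\section{Estimates at the Soft Edge}\label{sec:estimates}

In this section $\kappa$ is fixed, and implied constants may depend on it. We use
that $u(t)\asymp t^{-1/4}\e^{-\frac23t^{3/2}}$ as $t\to+\infty$.

\begin{lem}\label{lem:solution}
The system \eqref{softsystem} has a unique solution satisfying \eqref{softbc}.
Its components are nonnegative on $\R$, and
\[
y_j(t)=O\big(t^{1/2-j}u(t)^2\big),\qquad j\ge1,\ t\to+\infty .
\]
\end{lem}

\begin{proof}
The case $\kappa=1$ is clear, so let $\kappa\ge2$. Put $\eta_j=t^{j-1}y_j$ for
$1\le j\le\kappa-1$. By Lemma \ref{lem:chain}, the equations with $j\ge1$ take
the form
\[
\eta'=A(t)\eta-\frac{\kappa-1}\kappa\,u^2y_0\,e_1,\qquad
A(t)=-\sqrt t\,\big(N+o(1)\big).
\]
Here $e_1$ is the first basis vector, and $N$ is the constant lower bidiagonal
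matrix with
\[
N_{jj}=\frac{2j}\kappa,\qquad N_{j,j-1}=\frac{(\kappa-j)(j-1)}{2\kappa}.
\]
The eigenvalues of $N$ are distinct, positive and at most $2-2/\kappa$. Let
$G(t,s)$ be the propagator of $\eta'=A\eta$ from time $s$ to time $t$. Apply
Gronwall's inequality in an eigenbasis of $N$. For a sufficiently large $t_0$ we
obtain
\begin{equation}\label{propagator}
\|G(t,s)\|\ll\exp\Big(\big(2-\tfrac1\kappa\big)\int_t^s\sqrt r\,\dd r\Big),
\qquad t_0\le t\le s .
\end{equation}
Since $u(s)^2\ll u(t)^2\exp(-2\int_t^s\sqrt r\,\dd r)$, it follows that
\begin{equation}\label{kernelbound}
\int_t^\infty\|G(t,s)\|\,u(s)^2\,\dd s\ll t^{-1/2}u(t)^2 .
\end{equation}

If a solution satisfies \eqref{softbc}, then \eqref{propagator} gives
$G(t,s)\eta(s)\to0$ as $s\to\infty$. Hence
\begin{equation}\label{volterra}
\eta(t)=\frac{\kappa-1}\kappa\int_t^\infty G(t,s)e_1\,u(s)^2y_0(s)\,\dd s,\qquad
y_0(t)=1-\frac1\kappa\int_t^\infty(vy_0-\eta_1)\,\dd s .
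\end{equation}
Substitute the first equation into the second. By \eqref{kernelbound}, the result
is a contraction on bounded continuous functions $y_0$ on $[t_0,\infty)$, once
$t_0$ is large. So \eqref{volterra} has exactly one solution with $y_0$ bounded.
It solves \eqref{softsystem}, and it has $y_0\to1$ and $\eta=O(t^{-1/2}u^2)$. It
extends to $\R$ because the system is linear with smooth coefficients.

The off-diagonal entries of $A$ are nonpositive, so $G(t,s)$ has nonnegative
entries for $t\le s$. Since $y_0>0$ for large $t$, \eqref{volterra} gives
$y_j\ge0$ for large $t$. The off-diagonal coefficients of \eqref{softsystem} are
also nonpositive, so nonnegativity is preserved as $t$ decreases.
\end{proof}

\begin{lem}\label{lem:phibounds}
Let $0\le j\le\kappa-1$.
\begin{enumerate}
\item[(a)] Locally uniformly in $t$, the function $\varphi_j(t,\cdot)$ is bounded
on $\R$ and tends to $0$ at $-\infty$. For $j\ge1$ it also tends to $0$ at
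$+\infty$.
\item[(b)] For $j\ge1$, all large $t$ and all $z\in\R$,
\[
|\varphi_j(t,z)|\ll t^{j-1}u(t)^{-1}\e^{\frac23t^{3/2}} .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Choose $Z=Z(t)\ge1$ so that $z^2-t-p_j\ge z^2/2$ and $|q_j|\le z$ whenever
$z\ge Z$ and $1\le j\le\kappa$. We may take $Z$ constant on any compact set of
$t$. By Lemma \ref{lem:chain}, we may take $Z=2\sqrt t$ for large $t$.

Fix $t$, and let $\vartheta_j$ be a primitive of $z^2-t-p_j$. By
\eqref{softcont2} and \eqref{fbounds}, we have
$\varphi_1=C\e^{\vartheta_1(z)}+O(1)$ as $z\to+\infty$, for some constant $C$. If
$C\ne0$, the first row of \eqref{lax} would make $f$ unbounded. So $C=0$, and by
\eqref{defphi} every $\varphi_j$ grows at most polynomially as $z\to+\infty$.
Solving the second equation in \eqref{softcont2} from $+\infty$ now gives
\[
\varphi_j(t,z)=\int_z^\infty
\e^{\vartheta_j(z)-\vartheta_j(y)}(y+q_j)\,\varphi_{j-1}(t,y)\,\dd y,\qquad j\ge1 .
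\]
For $y\ge Z$ we have $|y+q_j|\le(4/y)\vartheta_j'(y)$. By induction,
\begin{equation}\label{right}
|\varphi_j(t,z)|\le(4/z)^j,\qquad z\ge Z,\ 0\le j\le\kappa .
\end{equation}

Put $\theta=z^3/3-tz$. The pair $\e^{\theta}\big(g(t,-z),f(t,-z)\big)$ solves the
first equation in \eqref{lax} and agrees with $(f,g)$ at $z=0$. Hence the two
pairs are equal. Together with \eqref{fbounds} and \eqref{right}, this gives
\begin{equation}\label{left}
0\le g\le\e^\theta\quad(z\in\R),\qquad
0\le f\le\frac{4u}{|z|}\,\e^\theta\quad(z\le-Z).
\end{equation}
By \eqref{defphi}, $\varphi_j$ is a combination of $f$ and $g$ with coefficients
polynomial in $z$. Part (a) therefore follows from \eqref{right} and
\eqref{left}.

For (b), the range $z\ge2\sqrt t$ is covered by \eqref{right}. Let
$z\le2\sqrt t$ and put $R=1+|z|/\sqrt t$. By \eqref{defphi} and Lemma
\ref{lem:chain},
\[
|\varphi_{j+1}|\ll\sqrt t\,|\varphi_{j-1}|+tR\,|\varphi_j|,
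\qquad\text{so}\qquad
|\varphi_j|\ll(tR)^{j-1}(f+g/u)\quad(j\ge1).
\]
Writing $z=\zeta\sqrt t$, we have $\theta=t^{3/2}(\zeta^3/3-\zeta)$. The function
$\zeta^3/3-\zeta$ is at most $2/3$ for $\zeta\le2$, and it decreases cubically as
$\zeta\to-\infty$. Hence $R^\kappa\e^\theta\ll\e^{\frac23t^{3/2}}$ for
$z\le2\sqrt t$. Now use \eqref{left}, together with $f\le1$ and $R\le3$ for
$|z|\le2\sqrt t$.
\end{proof}

\section{Contiguity Relations at the Hard Edge}\label{sec:hard}

We prove Proposition \ref{prop:hardcont} for finite $n$ and pass to the limit.
The orthogonal polynomials that appear were related to Painlev\'e~III by Chen and
Its \cite{CI}, but we need only their defining property.

Let $n\ge2$ and $s>0$. Put
\[
w_a(x)=x^{a+1}\e^{-x-s/x},\qquad
\Delta_n(a)=\det\Big(\int_0^\infty x^{i+j+a}\e^{-x-s/x}\,\dd x\Big)_{0\le i,j<n}.
\]
Let $\pi_a$ be the monic orthogonal polynomial of degree $n-1$ for $w_a$ on
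$(0,\infty)$, and set
\[
\rho_a=\pi_aw_a,\qquad C_a(\zeta)=\int_0^\infty\frac{\rho_a(x)}{x+\zeta}\,\dd x .
\]
Heine's formulas give
\[
\pi_a(0)=(-1)^{n-1}\frac{\Delta_{n-1}(a+2)}{\Delta_{n-1}(a+1)},\qquad
C_a(\zeta)=\frac{(-1)^{n-1}}{n!\,\Delta_{n-1}(a+1)}
\int\prod_{i<j}(\lambda_i-\lambda_j)^2
\prod_{k=1}^n\frac{w_a(\lambda_k)\,\dd\lambda_k}{\lambda_k+\zeta}.
\]
In particular, $C_a(0)=(-1)^{n-1}\Delta_n(a)/\Delta_{n-1}(a+1)$, and
\begin{equation}\label{finitepsi}
\psi_a^{(n)}:=\frac{C_a(\zeta)}{C_a(0)}
=\frac{\E\big[\e^{-s\sum1/\lambda_k}\prod_k(1+\zeta/\lambda_k)^{-1}\big]}
{\E\big[\e^{-s\sum1/\lambda_k}\big]},
\end{equation}
where the expectations refer to \eqref{laguerre} with $\beta=2$ and $\alpha=a$.

Take $s=t/n$ and $\zeta=z/n$. The expectations in \eqref{finitepsi} are
holomorphic and bounded by $1$ for $\Re t,\Re z>0$. By \eqref{l1} and Vitali's
theorem, they converge locally uniformly with all derivatives. Thus, for $t,z>0$
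and $a>-1$,
\begin{equation}\label{limits}
\psi_a^{(n)}\to\psi_a\ \text{with all derivatives},\qquad
s\partial_s\log\Delta_m(a)\to H_a(t)\quad(m=n-1,\,n).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:hardcont}]
Call a function on $(0,\infty)$ \emph{null} if it integrates to zero against all
polynomials of degree at most $n-2$. If $Q$ is a polynomial of degree at most
$n-1$ and $Qw_a$ is null, then $Qw_a$ is a multiple of $\rho_a$.

Write $D_x=x\partial_x$. For functions of the form (Laurent polynomial)$\times
w_a$, integration by parts produces no boundary terms. It shows that $\partial_x$,
$D_x$ and $x(D_x+n)$ preserve null functions. For the last of these, use
\[
\int x^{k+1}(D_x+n)\rho\,\dd x=(n-k-2)\int x^{k+1}\rho\,\dd x .
\]
Also $\partial_s\rho_a$ is null. Under the transform
$\rho\mapsto\int\rho(x)(x+\zeta)^{-1}\dd x$, the operator $D_x$ becomes
$D=\zeta\partial_\zeta$ and $\partial_x$ becomes $-\partial_\zeta$. On null
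functions, multiplication by $x$ becomes multiplication by $-\zeta$.

\smallskip\noindent\emph{Proof of \eqref{hc1}.}
The null function $\partial_s\rho_a=(x\partial_s\pi_a-\pi_a)w_{a-1}$ is a
multiple of $\rho_{a-1}$, because $\partial_s\pi_a$ has degree at most $n-2$. So
$\partial_sC_a$ is a multiple of $C_{a-1}$. Fixing the multiple at $\zeta=0$, we
get
\[
s\partial_s\psi_a^{(n)}
=\big(s\partial_s\log C_a(0)\big)\big(\psi_{a-1}^{(n)}-\psi_a^{(n)}\big).
\]
By \eqref{limits}, the first factor on the right tends to $H_a-H_{a+1}$.

\smallskip\noindent\emph{Proof of \eqref{hc2}.}
We have
\[
(s\partial_s+D_x)\rho_a=\big(s\partial_s\pi_a+D_x\pi_a+(a+1-x)\pi_a\big)w_a .
\]
Subtract $(a+1+s\partial_s\log\pi_a(0))\rho_a$. The polynomial factor then has
degree at most $n$ and vanishes at $0$. The difference is null, so it is a
multiple of $\rho_{a+1}$. Transforming and fixing the multiple at $\zeta=0$, we
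obtain
\[
(s\partial_s+D)\psi_a^{(n)}
=\Big(a+1+s\partial_s\log\frac{\pi_a(0)}{C_a(0)}\Big)
\big(\psi_a^{(n)}-\psi_{a+1}^{(n)}\big).
\]
Since $\pi_a(0)/C_a(0)=\Delta_{n-1}(a+2)/\Delta_n(a)$, the first factor on the
right tends to $a+1+H_{a+2}-H_a$.

\smallskip\noindent\emph{Proof of \eqref{hc0}.}
Let $b=(D_xw_a)/w_a=a+1-x+s/x$, and put
\[
\mathcal O=D_x^2-(a+1)D_x-s\partial_x+x(D_x+n)-s\partial_s
=D_x^2-bD_x+nx-s\partial_s .
\]
The first expression shows that $\mathcal O\rho_a$ is null. The second gives
\[
\mathcal O\rho_a
=\big(D_x^2\pi_a+bD_x\pi_a+(n-1)x\pi_a-s\partial_s\pi_a\big)w_a .
\]
The factor in parentheses is a polynomial, and its terms of degree $n$ cancel.
Hence $\mathcal O\rho_a$ is a multiple of $\rho_a$. It follows that
\[
\big(D^2-(a+1)D+s\partial_\zeta-\zeta(D+n)-s\partial_s\big)\psi_a^{(n)}
=c_n(s)\,\psi_a^{(n)}
\]
for some $c_n(s)$. Setting $\zeta=0$ and using \eqref{finitepsi}, we find
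$c_n(s)=s\partial_s\log\Delta_n(a)$. In the variables $(t,z)$, the operator on
the left is $-\mathcal M_{1,a}-zD/n$. Now let $n\to\infty$.
\end{proof}

\section{Proofs of the Main Results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:soft}]
Let $y$ be the solution from Lemma \ref{lem:solution}, and put
\[
F(t,z)=\sum_{j=0}^{\kappa-1}y_j(t)\varphi_j(t,z).
\]
By Proposition \ref{prop:softcont},
\begin{align*}
\mathcal L_\kappa\varphi_j
&=\big((\kappa-1-j)\partial_t+j(\partial_t+z)-v_j\big)\varphi_j\\
&=(\kappa-1-j)p_{j+1}\varphi_{j+1}+(jq_j-v_j)\varphi_j+j\varphi_{j-1}.
\end{align*}
The function $\varphi_\kappa$ does not occur for $j=\kappa-1$. The coefficient of
$\varphi_j$ in $\mathcal L_\kappa F$ is therefore
\[
\kappa y_j'+(\kappa-j)p_jy_{j-1}+(jq_j-v_j)y_j+(j+1)y_{j+1},
\]
which vanishes by \eqref{softsystem}. So $\mathcal L_\kappa F=0$.

Lemma \ref{lem:solution} and Lemma \ref{lem:phibounds}(b) give, uniformly in $z$,
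\[
|F-y_0f|\ll t^{-1/2}u(t)\,\e^{\frac23t^{3/2}}\ll t^{-3/4},\qquad t\to+\infty .
\]
For $z\ge0$ we have $\exp(-\int_t^\infty u)\le f\le1$ by \eqref{fbounds}.
Combining these facts with Lemma \ref{lem:phibounds}(a), we see that:
\begin{enumerate}
\item[(i)] $F$ is bounded on $[t_1,\infty)\times\R$ for every $t_1\in\R$;
\item[(ii)] $F\to0$ as $z\to-\infty$, locally uniformly in $t$;
\item[(iii)] $F\to1$ as $t\to+\infty$, uniformly in $z\ge0$.
\end{enumerate}

The function $\widetilde F(x,w)=F(\kappa^{2/3}x,\kappa^{1/3}w)$ satisfies
\[
\partial_x\widetilde F+\tfrac2\beta\,\partial_w^2\widetilde F
+(x-w^2)\partial_w\widetilde F=0 .
\]
Let $X$ be the diffusion of Proposition \ref{prop:BV}, started from $w$ at time
$x_0$. By It\^o's formula and (i), $\widetilde F(x,X_x)$ is a bounded martingale
up to the explosion time. If $X$ explodes, this martingale tends to $0$ by (ii).
Otherwise $X_x\to+\infty$, and it tends to $1$ by (iii). Hence
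$\widetilde F(x_0,w)=F_{\beta,w}(x_0)$, which is \eqref{spiked}.

Finally, let $w\to+\infty$. Then $\varphi_0\to1$ and $\varphi_j\to0$ for $j\ge1$,
so $F_\beta(x)=y_0(\kappa^{2/3}x)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tail}]
Write $T=-t\to+\infty$. The known expansion of the Hastings--McLeod solution,
which may be differentiated term by term \cite{DZ}, gives
\[
u=\sqrt{T/2}\,\big(1+O(T^{-3})\big),\qquad
u'=-\frac{1+O(T^{-3})}{2\sqrt{2T}} .
\]
We have $v=(u')^2+T^2/4-(u^2-T/2)^2$. From this and \eqref{chain},
\[
v=\frac{T^2}4+\frac1{8T}+O(T^{-4}),\qquad p_j=\frac T2+O(T^{-2}),\qquad
q_j=\frac{2j-1}{2T}+O(T^{-4}).
\]
Put $\xi_j=(T/2)^{-j/2}y_j$. Then \eqref{softsystem} becomes
\begin{equation}\label{tailsystem}
\kappa\frac{\dd\xi}{\dd T}
=\Big(-\frac{T^2}4-\frac1{8T}+\sqrt{\frac T2}\,K+\frac JT+O(T^{-5/2})\Big)\xi ,
\end{equation}
where
\[
(K\xi)_j=(\kappa-j)\xi_{j-1}+(j+1)\xi_{j+1},\qquad
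J=\operatorname{diag}\Big(\frac{3j^2-(\kappa+1)j}2\Big).
\]

Identify $\xi$ with the polynomial $\sum_j\xi_jx^j$. Then $K$ acts as
$(\kappa-1)x+(1-x^2)\partial_x$. Its eigenvectors are
\[
k_i=(1+x)^{\kappa-1-i}(1-x)^i,\qquad 0\le i\le\kappa-1,
\]
with the distinct eigenvalues $\kappa-1-2i$. Evaluation at $x=1$ is a left
eigenvector for the top eigenvalue.

Remove the scalar terms from \eqref{tailsystem} and use $r=T^{3/2}$ as the
variable. The coefficient matrix becomes $c_1K+c_2J/r+O(r^{-2})$, with constants
$c_1,c_2>0$. Levinson's theorem \cite[Chapter 3, Theorem 8.1]{CL} applies. It
shows that each nonzero solution of \eqref{tailsystem} has the form
\[
\xi=\big(Ck_i+o(1)\big)\,T^{(d_i-1/8)/\kappa}
\exp\Big(-\frac{T^3}{12\kappa}
+\frac{\kappa-1-2i}\kappa\,\frac{\sqrt2}3\,T^{3/2}\Big)
\]
for some $i$ and some $C\ne0$. Here $d_i$ is the $i$-th diagonal entry of $J$ in
the basis $(k_i)$.

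For $i\ge1$, the coefficients of $k_i$ sum to zero, so they take both signs. Our
solution is nonnegative by Lemma \ref{lem:solution}. Hence $i=0$ and $C>0$. The
number $d_0$ is the mean of $(3j^2-(\kappa+1)j)/2$ when $j$ is binomial with
parameters $\kappa-1$ and $\frac12$. The first two moments of $j$ are
$(\kappa-1)/2$ and $\kappa(\kappa-1)/4$, so $d_0=(\kappa-1)(\kappa-2)/8$. Thus
\[
\frac{d_0-1/8}\kappa=\frac18\Big(\kappa+\frac1\kappa-3\Big).
\]
Since $y_0=\xi_0$, the corollary follows on putting $T=\kappa^{2/3}|x|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hard}]
Write \eqref{hardsystem} as $\kappa tY'=(A_0+A_1(t))Y$, where $A_0$ is obtained
by replacing every $H_a$ by $0$. Then
\[
(A_0Y)_j=(j+1)(\alpha-j)Y_{j+1}-j(\alpha-j+1)Y_j .
\]
Since $\alpha>\kappa-2$, this is the forward equation of a pure death chain on
$\{0,\dots,\kappa-1\}$. So, for $r\ge0$, the matrix $\e^{rA_0}$ is a contraction
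in the $\ell^1$ norm and fixes $e_0=(1,0,\dots,0)$.

We have $H_a\le0$ and
\[
\int_0^t|H_a(s)|\,\frac{\dd s}s=-\log\E\big[\e^{-t\ee_2(a)}\big]<\infty .
\]
Hence $\|A_1(s)\|/s$ is integrable at $0$. By variation of constants, $Y$ solves
\eqref{hardsystem} and tends to $e_0$ if and only if it is bounded near $0$ and
\[
Y(t)=e_0+\frac1\kappa\int_0^t(t/s)^{A_0/\kappa}A_1(s)Y(s)\,\frac{\dd s}s .
\]
This equation is a contraction on bounded continuous functions on a short
interval $(0,t_0]$. Existence and uniqueness follow, and the solution extends to
$(0,\infty)$ by linearity.

Put
\[
L(t,z)=\sum_{j=0}^{\kappa-1}Y_j(t)\,\psi_{\alpha-j}(t,z).
\]
All the indices $\alpha-j$ exceed $-1$. For $a=\alpha-j$, we have
$\mathcal M_{\kappa,\alpha}=\mathcal M_{1,a}+(\kappa-1)t\partial_t+jD$. By
Proposition \ref{prop:hardcont},
\begin{align*}
\mathcal M_{\kappa,\alpha}\psi_a
&=\big((\kappa-1-j)\,t\partial_t+j(t\partial_t+D)-H_a\big)\psi_a\\
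&=U_j(\psi_a-\psi_{a-1})+V_j(\psi_a-\psi_{a+1})-H_a\psi_a .
\end{align*}
Here \eqref{hc1} is needed only for $j\le\kappa-2$, in which case $a>0$. Since
$U_{\kappa-1}=V_0=0$, the system \eqref{hardsystem} gives
$\mathcal M_{\kappa,\alpha}L=0$. Moreover, $L$ is bounded on
$(0,t_1]\times(0,\infty)$ for each $t_1$, and $L\to1$ as $(t,z)\to(0,0)$.

Fix $t,z>0$ and define
\[
T_x=t\e^{-\kappa x},\qquad
Z_x=\e^{-(\alpha+1)x-\sqrt2B_x}
\Big(z+t\int_0^x\e^{(\alpha+1-\kappa)y+\sqrt2B_y}\,\dd y\Big).
\]
Then $\dd Z=(T-\alpha Z)\,\dd x-\sqrt2\,Z\,\dd B$. The generator of $(T,Z)$,
killed at rate $Z$, is $-\mathcal M_{\kappa,\alpha}$. Hence
\[
L(T_x,Z_x)\exp\Big(-\int_0^xZ_y\,\dd y\Big)
\]
is a bounded martingale, and it converges almost surely. Realise
$\ee_\beta(\alpha)$ by the integral in \eqref{functional}. Then
\[
\int_0^\infty Z_x\,\dd x=zM_0+t\ee_\beta(\alpha)<\infty .
\]
In particular, $(T_x,Z_x)\to(0,0)$ along a sequence of times tending to infinity.
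This identifies the limit of the martingale, and we obtain
\[
L(t,z)=\E\big[\e^{-zM_0-t\ee_\beta(\alpha)}\big].
\]
Letting $z\downarrow0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:moments}]
The factor $P_n(0)^s$ changes the exponent in \eqref{laguerre} from $\alpha_0$ to
$\alpha$. The ratio in the corollary therefore equals $\E[S_n^h]$, where
$S_n=(\kappa n)^{-1}\sum_k1/\lambda_k$ and the ensemble has exponent $\alpha$. By
\eqref{l1}, $S_n\to\ee_\beta(\alpha)$ in law.

Let $\Gamma_r$ denote a gamma variable of sh parameter $r$. By \cite{DE}, the
$\lambda_k$ are the eigenvalues of $WW^{\mathsf T}$, where $W$ is lower
bidiagonal with independent entries
\[
W_{ii}^2\overset{\mathrm d}{=}\Gamma_{\alpha+1+\kappa(n-i)},\qquad
W_{i+1,i}^2\overset{\mathrm d}{=}\Gamma_{\kappa(n-i)} .
\]
The squared norms $m_i$ of the columns of $W^{-1}$ satisfy
\[
m_n=W_{nn}^{-2},\qquad m_i=\big(1+W_{i+1,i}^2\,m_{i+1}\big)W_{ii}^{-2}.
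\]
By the beta--gamma identity and downward induction, each $m_i$ has the law of
$1/\Gamma_{\alpha+1}$. Since $\sum_k1/\lambda_k=\sum_im_i$, Minkowski's
inequality gives
\[
\sup_n\E[S_n^r]<\infty,\qquad1\le r<\alpha+1 .
\]
As $\alpha>0$, we can choose such an $r$ larger than $\Re h$. The first assertion
follows by uniform integrability, and $\E[\ee_\beta(\alpha)^r]<\infty$ by Fatou's
lemma.

For the second assertion we proceed as in \cite{ABKSW}. Take
$x=c+\ee_\beta(\alpha)$ in
\[
x^h=\frac1{\Gamma(m-h)}\int_0^\infty t^{m-h-1}x^m\e^{-tx}\,\dd t ,
\]
and take expectations. Fubini's theorem applies because $\E[x^{\Re h}]<\infty$.
By Theorem \ref{thm:hard},
\[
\E\big[x^m\e^{-tx}\big]
=(-1)^m\frac{\dd^m}{\dd t^m}\Big(\e^{-ct}\sum_{j=0}^{\kappa-1}Y_j(t)\Big),
\]
which gives the stated formula.
\end{proof}

\end{document}
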